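\documentclass[final,leqno]{siamltex704}
\usepackage{amsmath,amsfonts,amssymb}
\numberwithin{equation}{section}
\def\LL{{\mathcal{L}}}
\def\HH{{\mathcal{H}}}
\def\CC{{\mathcal{C}}}
\def\R{{\mathbb{R}}}
\def\3bar{{|\hspace{-.02in}|\hspace{-.02in}|}}
\def\osc{\operatornamewithlimits{osc}}
\def\cof{\operatorname{cof}}
\def\sym{\operatorname{sym}}
\def\dist{\operatorname{dist}}
\newtheorem{remark}{Remark}[section]
\newtheorem{algorithm}{Algorithm}[section]

\title{A Variational Theory and a Primal-Dual Galerkin Method for Elliptic Equations in Non-Divergence Form with Measurable Coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Every uniformly elliptic equation in non-divergence form with measurable coefficients is shown to have a well-posed variational formulation of essentially first order. No continuity, Cord\`es condition or uniqueness hypothesis is needed, and the dimension is arbitrary. The formulation is weighted by a positive solution $m$ of the adjoint equation. It rests on a new regularity theorem: solutions have $1+\delta$ derivatives in $L^2(m)$, where $\delta>0$ depends only on the ellipticity and the domain. The same theorem identifies the domain of the square root of the operator, and shows that non-uniqueness of solutions can only come from non-uniqueness of $m$. A planar counterexample shows that the usual weighted Sobolev space cannot serve, and that the classical Kato estimate is false in general. Given $m$, a primal-dual Galerkin method is stable for every meshsize, converges at an algebraic rate for all coefficients, and has a uniform multilevel preconditioner.
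\end{abstract}

\section{Introduction}
We study the Dirichlet problem
\begin{equation}\label{model}
\LL u:=-\sum_{i,j=1}^d a_{ij}\partial^2_{ij}u=f\quad\text{in }\Omega,\qquad u=0\quad\text{on }\partial\Omega,
\end{equation}
on a bounded Lipschitz domain $\Omega\subset\R^d$, $d\ge2$. The matrix $a=(a_{ij})$ is measurable and symmetric, and
\begin{equation}\label{ell}
\alpha|\xi|^2\le a(x)\xi\cdot\xi\le\beta|\xi|^2\qquad\forall x,\xi\in\R^d,
\end{equation}
with $\alpha>0$. Nothing else is assumed about $a$. This is all one knows about the linearization of a general Bellman or Isaacs equation.

For the operator $-\nabla\cdot(a\nabla u)$, condition (\ref{ell}) alone gives a well-posed weak form, a small gain of regularity \cite{meyers}, stable Galerkin methods, and uniform preconditioners. No such theory has been available for (\ref{model}), and two results rule it out in the usual Sobolev spaces. For $d\ge3$, different smooth approximations of $a$ can lead to different limits of the solutions \cite{nadirashvili,safonov}. Moreover, Le, Sun and Tran \cite{lst} recently showed that these limits need not have locally bounded variation.

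Finite element methods for (\ref{model}) have therefore been built on strong solutions. The method of Smears and S\"uli \cite{smears} requires the Cord\`es condition, which also underlies the recent work \cite{hms,st}. The methods of \cite{fhn,nz} are analyzed for continuous coefficients. The minimal residual methods of \cite{gt} converge when the residual can be made small by $W^{2,d}$ functions. The starting point of this paper is the primal-dual weak Galerkin method of Wang and Wang \cite{ww}. Its analysis assumes $H^2$-regularity, piecewise continuous coefficients and a fine mesh. Its $H^1$ and $L^2$ estimates also need $C^1$ coefficients, because the regularity of the dual problem is not known otherwise.

Our aim is a variational theory for (\ref{model}) under (\ref{ell}) alone. By an {\em adjoint weight} we mean a function $m\in L^1_{\rm loc}(\R^d)$, positive almost everywhere, such that
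\begin{equation}\label{adj}
\int_{\R^d} (a:D^2\varphi)\,m\,dx=0\qquad\forall\varphi\in C_c^\infty(\R^d).
\end{equation}
Such a weight exists once $a$ is suitably extended outside $\Omega$. We consider the bilinear form
$$
b(u,v)=\int_\Omega(\LL u)\,v\,m\,dx
$$
on spaces $\HH^t$ of functions with $t$ derivatives in $L^2(m)$. Here smoothness is measured by local approximation with affine functions, not by the gradient. We prove that there is $\delta=\delta(d,\alpha,\beta,\Omega)>0$ for which the following hold, for every $a$ and every $m$.
\begin{enumerate}
\item For $0<s\le\delta$, the form $b$ is bounded and {\em inf-sup} stable on $\HH^{1+s}\times\HH^{1-s}$. Its solution lies in $\HH^{1+\delta}$ when $f\in L^2(m)$ (Theorem \ref{T:infsup}). The limits of smooth approximations are exactly these variational solutions (Corollary \ref{C:good}).
\item The domain of the square root of $\LL$ in $L^2(m)$ is $\HH^1$ (Theorem \ref{T:kato}).
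\item A primal-dual Galerkin method with splines of degree $k$ has error $O(h^{\delta-s})$ in $\HH^{1+s}$ for every $f\in L^2(m)$. On a cube the error is $O(h^{k-s})$ for smooth solutions. The preconditioned system has a condition number independent of $h$ (Theorems \ref{T:error} and \ref{T:cond}).
\end{enumerate}
The choice of spaces is essential. Already in the plane, the Poincar\'e inequality can fail for $m$ (Theorem \ref{T:counter}), so the Lax--Milgram lemma in the weighted Sobolev space is not available.

Multiplication by an adjoint solution is a classical device in homogenization \cite{al}, and it has been used with finite elements in \cite{css,llm}. The properties of $m$ that we need are due to Bauman \cite{bauman} and to Fabes and Stroock \cite{fs}. The closest earlier result is that of Escauriaza, Hidalgo-Palencia and Hofmann \cite{ehh}. They proved the Kato estimate $\|\LL^{1/2}u\|_{L^2(m)}\approx\|\nabla u\|_{L^2(m)}$ on $\R^d$, and its analogue for the adjoint, under the hypothesis that $m$ is a Muckenhoupt $A_2$ weight. For the Dirichlet problem, Theorem \ref{T:kato} needs no such hypothesis, and Theorem \ref{T:counter} shows that the gradient norm then has to be replaced.

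Two limitations should be stated. The numerical method takes $m$ as an input. This is one adjoint solution, independent of $f$, and we give no rate for computing it. Also, the {\em inf-sup} condition is not proved at the endpoint $s=0$.

Section \ref{S:pre} collects the results that we quote. Section \ref{S:spaces} introduces the spaces, and Section \ref{S:alg} the numerical method. The regularity theorem is proved in Section \ref{S:reg}, and well-posedness in Section \ref{S:stab}. Section \ref{S:err} contains the error and condition number estimates. The counterexample is in Section \ref{S:counter}.

\section{Preliminaries}\label{S:pre}
Functions on $\Omega$ are extended by zero. We write $dm=m\,dx$ and $m(D)=\int_Ddm$. The norm of $L^2(D,m)$ is $\|\cdot\|_D$, and $\|\cdot\|$ and $(\cdot,\cdot)$ refer to $D=\Omega$. For a ball $B$, we denote by $\tau B$ its concentric dilate and set $\langle g\rangle_B=m(B)^{-1}\int_Bg\,dm$. Unless indicated otherwise, constants depend only on $d,\alpha,\beta,\Omega$ and the spline degree. They never depend on $m$ or on the smoothness of $a$. We write $X\approx Y$ if $cY\le X\le CY$.

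In (P1)--(P4) below, $a$ and $m$ are smooth. We call $v\in C(B)$ a {\em local solution} in a ball $B$ if $v=0$ on $B\setminus\Omega$ and $\LL v=0$ classically in $B\cap\Omega$. We put $\nabla v=0$ outside $\Omega$.

\smallskip
(P1) \cite[Theorems 9.1, 9.30, Corollary 9.29]{gilbarg}. Let $U=B\cap\Omega$, $\mu\ge0$ and $F\in L^\infty(U)$. The problem $\mu w+\LL w=F$ in $U$, $w=0$ on $\partial U$, has a unique solution $w\in C(\overline U)\cap\bigcap_{p<\infty}W^{2,p}_{\rm loc}(U)$, and the comparison principle holds. For $U=\Omega$ and $\mu=0$, there is $\gamma>0$ with $\|w\|_{C^\gamma(\overline\Omega)}\le C\|F\|_{L^d(\Omega)}$.

\smallskip
(P2) (Krylov--Safonov; \cite[Corollaries 9.24, 9.28]{gilbarg}, \cite[Theorem 4.8]{cc}.) A local solution in a ball $B$ of radius at most $1$ satisfies, for $0<\tau<1$ and $p>0$,
$$
\osc_{\tau B}v\le C\tau^\gamma\osc_Bv,\qquad
\sup_{\frac34B}|v|\le C_p\Big(\frac1{|B|}\int_B|v|^p\,dx\Big)^{1/p}.
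$$

(P3) (Lin \cite{lin}; in this form \cite[Proposition 3.1]{ass}.) There is $\varepsilon>0$ with the following property. Let $B$ have radius $\rho$, and let $\LL v=0$ and $|v|\le1$ in $2B$. For $M>0$, all $x\in B$ outside a set of measure $C\rho^d(M\rho^2)^{-\varepsilon}$ satisfy
\begin{equation}\label{taylor}
|v(y)-v(x)-\nabla v(x)\cdot(y-x)|\le M|y-x|^2\qquad\forall y\in2B.
\end{equation}

(P4) \cite[Theorem 2.1]{fs}, \cite{cf}. There is $q\ge1$ such that, for all balls $B$ and all $g\ge0$,
\begin{equation}\label{Ainf}
\Big(\frac1{|B|}\int_Bm^{\frac d{d-1}}dx\Big)^{\frac{d-1}d}\le C\frac{m(B)}{|B|},\qquad
\Big(\frac1{|B|}\int_Bg^{1/q}dx\Big)^q\le C\langle g\rangle_B .
\end{equation}
In particular $m(S)\ge c(|S|/|B|)^qm(B)$ for $S\subset B$, and $m$ is doubling.

\smallskip
(P5) (Gehring's lemma for a doubling measure; see \cite{zg}.) Let $g\ge0$ and $\langle g^2\rangle_B^{1/2}\le C\langle g\rangle_{4B}<\infty$ whenever $4B\Subset B_*$. Then $\langle g^p\rangle_{\frac34B_*}^{1/p}\le C'\langle g^2\rangle_{B_*}^{1/2}$ for some $p>2$. Both $p$ and $C'$ depend only on $C$ and the doubling constant.

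\smallskip
(P6) (Kato \cite{kato1,kato2}.) Let $A$ be a maximal accretive operator with bounded inverse in a Hilbert space. Set
$$
K(\rho,u)=\inf_{z\in D(A)}\big(\|u-z\|+\rho^2\|Az\|\big).
$$
For $0<t<2$, the Heinz--Kato inequality and the spectral theorem for $(A^*A)^{1/2}$ give
\begin{equation}\label{Kfun}
\|A^{t/2}u\|^2\approx\int_0^\infty\rho^{-2t}K(\rho,u)^2\,\frac{d\rho}\rho .
\end{equation}
The right side is finite exactly on $D(A^{t/2})$. The constants depend only on $t$, locally uniformly. For $0<\theta<\frac12$ one has $D(A^\theta)=D(A^{*\theta})$, and each of $\|A^\theta u\|$, $\|A^{*\theta}u\|$ is at most $\tan\frac{\pi(1+2\theta)}4$ times the other.

\section{Adjoint Weights and Weighted Spaces}\label{S:spaces}
A {\em smooth approximation} of $(a,m)$ is a sequence of smooth matrices $a_n$ satisfying (\ref{ell}), with smooth adjoint weights $m_n$, such that $a_n\to a$ almost everywhere and $m_n\to m$ weakly in $L^1_{\rm loc}$.

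\begin{lemma}\label{L:weight}
Every pair $(a,m)$ has a smooth approximation, and $m$ satisfies (\ref{Ainf}). If $a_n\to a$ almost everywhere, where the $a_n$ are smooth, satisfy (\ref{ell}) and have a common period cell, then a subsequence is part of a smooth approximation of $(a,m)$ for some $m$. In particular, every periodic $a$ has an adjoint weight.
\end{lemma}

\begin{proof}
Given $m$, take mollifiers $\rho_n$ and set $m_n=m*\rho_n$ and $a_n=((ma)*\rho_n)/m_n$. These satisfy (\ref{ell}) and (\ref{adj}), and $a_n\to a$ almost everywhere. The inequalities (\ref{Ainf}) pass to weak limits.

In the periodic case, the Fredholm alternative and the maximum principle give smooth positive periodic adjoint weights $m_n$ of mean one. By (\ref{Ainf}), a subsequence converges weakly in $L^{d/(d-1)}_{\rm loc}$. The limit satisfies (\ref{adj}) and (\ref{Ainf}), so it is positive almost everywhere.
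\end{proof}

Let $W$ be the space of functions in $W^{2,\infty}(\Omega)$ that vanish on $\partial\Omega$. Let $\psi$ be a convex $C^{1,1}$ function that vanishes near $0$. For $v\in W$ the function $\psi(v)$ has compact support in $\Omega$, so it can be used in (\ref{adj}). This gives
\begin{equation}\label{chain}
\int\psi'(v)\,\LL v\,dm=\int\psi''(v)\,a\nabla v\cdot\nabla v\,dm\ge0 .
\end{equation}
Taking $\psi(\tau)=\frac12(|\tau|-\eta)_+^2$ and letting $\eta\to0$, we obtain
\begin{equation}\label{energy}
b(v,v)=\int_\Omega a\nabla v\cdot\nabla v\,dm .
\end{equation}
For smooth $a$ and $m$, the same argument applies to the solutions in (P1).

For a ball $B$, let $P(B)$ be the space of affine functions if $B\subset\Omega$, and let $P(B)=\{0\}$ otherwise. Define
$$
e_u(B)=\min_{\ell\in P(B)}\|u-\ell\|_B,\qquad
E_r(u)^2=r^{-d}\int_{\R^d}e_u(B(x,r))^2\,dx .
$$
If $B'\subset B$, then $P(B)\subset P(B')$ and $e_u(B')\le e_u(B)$. Hence $E_r$ is a seminorm with
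\begin{equation}\label{mono}
E_r(u)\le C\|u\|,\qquad E_r(u)\le(R/r)^{d/2}E_R(u)\quad(r\le R).
\end{equation}
Our intrinsic measure of smoothness is
$$
N_t(u)^2=\|u\|^2+\int_0^1r^{-2t}E_r(u)^2\,\frac{dr}r .
$$
For $m=1$ and $t=1$, this is a form of Dorronsoro's characterization of $H^1$ \cite{dorronsoro}.

For computation we use an equivalent multilevel norm. Fix $k\ge2$ and put $h_j=2^{-j}$. Let $V_j$ be the span of those tensor product B-splines $N_{j,i}$ of degree $k$ on the grid $h_j\mathbb Z^d$ whose support lies in $\overline\Omega$. If $\Omega=(0,1)^d$, we take instead all splines of degree $k$ on this grid that vanish on $\partial\Omega$, with their B-spline basis. In both cases $V_0\subset V_1\subset\dots\subset W$. Let $Q_j$ be the $L^2(m)$ projection onto $V_j$, and let $Q_{-1}=0$.

\begin{lemma}\label{L:spline}
There is $\kappa=\kappa(d,k)$ such that, for $u\in L^2(\Omega,m)$ and $v=\sum_ic_iN_{j,i}\in V_j$,
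$$
\|u-Q_ju\|\le CE_{\kappa h_j}(u),\qquad
\|\LL v\|\le Ch_j^{-2}\|v\|,\qquad
\|v\|^2\approx\sum_ic_i^2\|N_{j,i}\|^2 .
$$
\end{lemma}

\begin{proof}
A polynomial $p$ of coordinate degree $k$ exceeds half of its maximum modulus on a grid cell $T$ on some ball of comparable size in $T$. By doubling, $\max_Tp^2\approx m(T)^{-1}\|p\|_T^2$. The B-splines that do not vanish on $T$ are linearly independent there. The last two assertions follow.

For the first, it suffices to use the B-splines of the full grid that are supported in $\overline\Omega$. For each of them choose a cell $T_i$ in its support. Let $c_i(u)$ be the coefficient of $N_{j,i}$ in the $L^2(T_i,m)$ projection of $u$ onto polynomials of coordinate degree $k$, and set $\Pi u=\sum_ic_i(u)N_{j,i}$. Let $B_T$ be a ball of radius $Ch_j$ that contains all B-spline supports meeting $T$. Then $\|\Pi u\|_T\le C\|u\|_{B_T}$, and $\Pi\ell=\ell$ on $T$ for $\ell\in P(B_T)$. Thus $\|u-\Pi u\|_T\le Ce_u(B(x,\kappa h_j))$ for all $x\in T$. Square, average over $x\in T$, and sum over $T$.
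\end{proof}

In particular $V=\bigcup_jV_j$ is dense in $L^2(\Omega,m)$. For $t\in\R$ we set
$$
u_j=(Q_j-Q_{j-1})u,\qquad\|u\|_t^2=\sum_{j\ge0}4^{jt}\|u_j\|^2,
$$
and we let $\HH^t$ be the completion of $V$ in this norm. The dual of $\HH^t$ under $(\cdot,\cdot)$ is $\HH^{-t}$.

\section{Primal-Dual Galerkin Method}\label{S:alg}
Let $h=h_J$ and $V_h=V_J$. For $\frac12\le t\le\frac32$, define on $V_h$ the weighted version of the multilevel operator of Bramble, Pasciak and Xu \cite{bpx},
$$
\CC_tF=\sum_{j=0}^J4^{-jt}\sum_i\frac{(F,N_{j,i})}{\|N_{j,i}\|^2}\,N_{j,i}.
$$
By Lemma \ref{L:spline}, $(\CC_tF,F)\approx\sum_{j\le J}4^{-jt}\|Q_jF\|^2\approx\|F\|_{-t}^2$ for $F\in V_h$. Therefore
\begin{equation}\label{bpx}
(\CC_t^{-1}v,v)\approx\|v\|_t^2\qquad\forall v\in V_h .
\end{equation}
Fix a small $s>0$. We measure a residual $F\in L^2(\Omega,m)$ by
$$
\3bar F\3bar^2=(\CC_{1-s}Q_JF,F)+h^{2-2s}\|F\|^2 .
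$$
This combination of a discrete dual norm and a scaled $L^2$ norm goes back to Bramble, Lazarov and Pasciak \cite{blp}. The method minimizes $\3bar f-\LL v\3bar$ over $v\in V_h$. With the dual variable $\lambda_h=\CC_{1-s}Q_J(f-\LL u_h)$, the optimality conditions form a symmetric system.

\begin{algorithm}\label{A:pd}\emph{(Weighted Primal-Dual Galerkin Method)}
Find $(u_h;\lambda_h)\in V_h\times V_h$ such that
\begin{align*}
(\CC_{1-s}^{-1}\lambda_h,w)+b(u_h,w)&=(f,w)&&\forall w\in V_h,\\
b(v,\lambda_h)-h^{2-2s}(\LL u_h,\LL v)&=-h^{2-2s}(f,\LL v)&&\forall v\in V_h .
\end{align*}
\end{algorithm}

Eliminating $\lambda_h$ leaves a symmetric operator $S_h$ on $V_h$ with $(S_hv,v)=\3bar\LL v\3bar^2$. The inverse of $\CC_{1-s}$ is never formed.

\section{Weighted Regularity}\label{S:reg}
In this section $a$ and $m$ are smooth. We first bound the Dirichlet inverse in $L^2(m)$. The argument has to avoid the Poincar\'e inequality.

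\begin{lemma}\label{L:inverse}
Let $B$ have radius $R$, let $U=B\cap\Omega$, and let $w$ be a solution as in (P1). Then $\|w\|_U\le CR^2\|\LL w\|_U$.
\end{lemma}

\begin{proof}
Let $T=(1+R^2\LL)^{-1}$ with zero boundary values on $\partial U$. This operator preserves positivity. Let $F\ge0$ be bounded and $z=TF$. In (\ref{chain}), let $\psi'$ increase to the indicator function of $(0,\infty)$. Since $\LL z=0$ almost everywhere on $\{z=0\}$, we get $\int_U\LL z\,dm\ge0$. Hence
$$
\int_UTF\,dm\le\int_UF\,dm .
$$

Choose coordinates with $-2R\le x_1\le0$ on $B$, and put $y=\exp(x_1/(R\sqrt\alpha))$. Then $(1+R^2\LL)y\le0$ and $c\le y\le1$. By comparison, $T1\le1-y\le1-c$. Positivity gives $(TF)^2\le T1\cdot T(F^2)$ for any bounded $F$, so that $\|TF\|_U\le\sqrt{1-c}\,\|F\|_U$. Apply this to $w=T(w+R^2\LL w)$ and absorb $\|w\|_U$.
\end{proof}

The next lemma says that local solutions do satisfy a Poincar\'e inequality, and even one with exponent $1$. Its proof uses the sliding paraboloids of \cite{savin}.

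\begin{lemma}\label{L:osc}
Let $v$ be a local solution in a ball $B_*$ of radius at most $1$. If $B$ has radius $r$ and $2B\Subset B_*$, then
$$
\osc_Bv\le Cr\langle|\nabla v|\rangle_{2B}.
$$
\end{lemma}

\begin{proof}
{\em Step 1.} We claim that, for $0<\theta<1$ and any ball $B'$ of radius $\rho$ with $4B'\Subset B_*$,
\begin{equation}\label{step1}
\osc_{B'}v\le\theta\osc_{4B'}v+C_\theta\,\rho\,\langle|\nabla v|\rangle_{4B'} .
\end{equation}
After rescaling we may assume $\rho=1$, $\osc_{4B'}v=1$ and $\osc_{B'}v\ge\theta$. Changing the sign of $v$ if necessary, we have $\osc_{B'}v_+\ge\theta/2$. For $M\ge1$ and $y\in B'$, set
$$
z(y)=\max_{x\in\overline{3B'}}\big(v_+(x)-M|x-y|^2\big).
$$
Every maximizer satisfies $|x-y|\le M^{-1/2}$. By (P2), $0\le z-v_+\le CM^{-\gamma/2}$. Fix $M=M(\theta)$ so that this bound is at most $\theta/4$. Then $\osc_{B'}z\ge\theta/4$, and $z$ is $8M$-Lipschitz.

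Consequently, the values of $z$ on two subsets of $B'$ of measure at least $c_\theta$ differ by at least $\theta/8$. The unweighted $L^1$ Poincar\'e inequality gives $\int_{B'}|\nabla z|\,dx\ge c_\theta$. As $|\nabla z|\le8M$, the set $Y=\{y\in B':|\nabla z(y)|\ge c_\theta\}$ has $|Y|\ge c_\theta$, after $c_\theta$ is decreased.

Let $y\in Y$ and let $x$ be a maximizer. Then $2M(x-y)=\nabla z(y)\ne0$, so $v_+(x)>z(y)\ge0$. Thus $x\in\Omega$ and $v$ is smooth near $x$, with
$$
\nabla v(x)=2M(x-y),\qquad D^2v(x)\le2MI .
$$
The equation and (\ref{ell}) then give $|D^2v(x)|\le CM$. So $Y$ lies in the image of
$$
S=\{x\in3B'\cap\Omega:\ |\nabla v(x)|\ge c_\theta,\ |D^2v(x)|\le CM\}
$$
under the map $x\mapsto x-\nabla v(x)/(2M)$, whose Jacobian is bounded on $S$. The area formula gives $|S|\ge c|Y|$. By (P4), $m(S)\ge c'_\theta\,m(4B')$. Hence $\langle|\nabla v|\rangle_{4B'}\ge c_\theta c'_\theta$, which proves (\ref{step1}).

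{\em Step 2.} Let $r=1$ and $N=dq$, and define
$$
\Phi=\sup\Big\{\rho^N\osc_{B(x,\rho)}v:\ B(x,2\rho)\subset2B\Big\}<\infty .
$$
Two points of such a ball $B(x,\rho)$ are joined by a chain of at most $20$ balls $B'$ of radius $\rho/8$ with centers in $B(x,\rho)$. Each ball $4B'$ competes in the definition of $\Phi$. By (P4), $\rho^N\langle|\nabla v|\rangle_{4B'}\le C\langle|\nabla v|\rangle_{2B}$. Summing (\ref{step1}) along the chain gives
$$
\Phi\le20\cdot2^N\theta\,\Phi+C_\theta\langle|\nabla v|\rangle_{2B}.
$$
Choose $\theta=2^{-N}/40$.
\end{proof}

\begin{lemma}\label{L:meyers}
There is $p>2$ such that every local solution $v$ in a ball $B$ of radius $R\le1$ satisfies
$$
\sup_{\frac34B}|v|+R\,\langle|\nabla v|^p\rangle_{\frac12B}^{1/p}\le C\langle v^2\rangle_B^{1/2}.
$$
\end{lemma}

\begin{proof}
The bound on the supremum follows from (P2) with exponent $2/q$ and from (\ref{Ainf}). Let $\chi\in C_c^\infty(B)$. The function $\chi^2(|v|-\eta)_+^2$ has compact support in $B\cap\Omega$, so it can be used in (\ref{adj}). Expand its Hessian, use $\LL v=0$ and Young's inequality, and let $\eta\to0$. This gives the Caccioppoli inequality
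\begin{equation}\label{cacc}
\int\chi^2|\nabla v|^2\,dm\le C\int\big(|\nabla\chi|^2+|D^2(\chi^2)|\big)v^2\,dm .
\end{equation}

Let $B'$ have radius $r$, with $4B'\Subset B$. If $2B'\subset\Omega$, we may subtract a constant from $v$ in (\ref{cacc}). Otherwise $v$ vanishes at a point of $2B'$. In both cases, by Lemma \ref{L:osc},
$$
\langle|\nabla v|^2\rangle_{B'}^{1/2}\le Cr^{-1}\osc_{2B'}v\le C\langle|\nabla v|\rangle_{4B'} .
$$
Apply (P5) with $B_*=\frac23B$, and bound $\langle|\nabla v|^2\rangle_{B_*}$ by (\ref{cacc}).
\end{proof}

By (P3), a local solution is close to an affine function near most points. Lemma \ref{L:meyers} shows that the other points carry little energy.

\begin{lemma}\label{L:decay}
There is $\delta\in(0,\frac18]$ such that every local solution $v$ in a ball $B$ of radius $R\le1$ satisfies
$$
r^{-d}\int_{\frac14B}e_v(B(x,r))^2\,dx\le C(r/R)^{2+8\delta}\|v\|_B^2\qquad\text{for }0<r\le R/2 .
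$$
\end{lemma}

\begin{proof}
Rescale so that $R=1$, $m(B)=1$ and $\|v\|_B=1$. We may assume that $r$ is small. Put $M=r^{-1/2}$ and $\rho=r^{1/8}$. Call $x\in\frac14B$ {\em good} if $B(x,r)$ misses $\Omega$, or if $B(x,r)\subset\Omega$ and the inequality in (\ref{taylor}) holds for all $y\in B(x,r)$. Let $Z$ be the set of the other points of $\frac14B$.

At a good point, $e_v(B(x,r))^2\le M^2r^4m(B(x,r))$. The good points therefore contribute at most $Cr^3$.

Since $\Omega$ is Lipschitz, the points of $B$ within distance $4\rho$ of $\partial\Omega$ have measure at most $C\rho$. The rest of $\frac14B\cap\Omega$ is covered by at most $C\rho^{-d}$ balls of radius $\rho$ whose doubles lie in $\frac34B\cap\Omega$. There $|v|\le C$, and (P3) gives
$$
|Z|\le C\rho+C(M\rho^2)^{-\varepsilon}\le C(r^{1/8}+r^{\varepsilon/4}).
$$

For any $x\in\frac14B$, either $P(B(x,r))$ contains the constants or $v$ vanishes at a point of $B(x,r)$. Hence, by Lemma \ref{L:osc},
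$$
e_v(B(x,r))^2\le m(B(x,r))\Big(\osc_{B(x,r)}v\Big)^2\le Cr^2\int_{B(x,2r)}|\nabla v|^2\,dm .
$$
Let $\vartheta(y)=|Z\cap B(y,2r)|/|B(y,2r)|$. Then $0\le\vartheta\le1$, the support of $\vartheta$ lies in $\frac12B$, and $\int\vartheta\,dx=|Z|$. By the first inequality in (\ref{Ainf}), $\int\vartheta\,dm\le C|Z|^{1/d}$. Fubini's theorem, H\"older's inequality and Lemma \ref{L:meyers} yield
$$
r^{-d}\int_Ze_v(B(x,r))^2\,dx\le Cr^2\int|\nabla v|^2\vartheta\,dm\le Cr^2|Z|^{\frac1d(1-\frac2p)} .
$$
The lemma follows.
\end{proof}

From now on $\delta$ is the number in Lemma \ref{L:decay}.

\begin{theorem}\label{T:reg}
Let $u$ solve (\ref{model}) with $f\in L^\infty(\Omega)$. Then
\begin{equation}\label{reg}
E_r(u)\le C(r/R)^{1+2\delta}\big(\|u\|+R^2\|f\|\big)\qquad\text{for }0<r\le R\le1 .
\end{equation}
\end{theorem}

\begin{proof}
Let $B=B(x_0,R)$ and $r\le R/2$. Solve $\LL w=f$ in $B\cap\Omega$ with zero boundary values, and extend $w$ by zero. By Lemma \ref{L:inverse}, $\|w\|_B\le CR^2\|f\|_B$. Let $\ell\in P(B)$ attain the minimum in $e_u(B)$. Then $v=u-w-\ell$ is a local solution in $B$, and $\|v\|_B\le e_u(B)+\|w\|_B$. For any ball $B'\subset B$ we have $\ell\in P(B')$, so $e_u(B')\le e_v(B')+\|w\|_{B'}$. Lemma \ref{L:decay} gives
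$$
r^{-d}\int_{\frac14B}e_u(B(x,r))^2\,dx\le C(r/R)^{2+8\delta}e_u(B)^2+CR^4\|f\|_B^2 .
$$
Multiply by $R^{-d}$ and integrate over $x_0\in\R^d$. The result is
$$
E_r(u)\le C_0(r/R)^{1+4\delta}E_R(u)+CR^2\|f\| .
$$
Fix $\tau\le\frac12$ with $C_0\tau^{2\delta}\le1$. Then $E_{\tau R}(u)\le\tau^{1+2\delta}E_R(u)+CR^2\|f\|$ for all $R\le1$. Since $1+2\delta<2$, iteration gives (\ref{reg}) for $r=\tau^nR$. The other radii follow from (\ref{mono}).
\end{proof}

\section{Stability and Solvability}\label{S:stab}
We return to a measurable $a$ and an arbitrary adjoint weight $m$. Fix a smooth approximation $(a_n,m_n)$, and let $G_n$ be the solution operator of (\ref{model}) for $a_n$.

\begin{lemma}\label{L:operator}
There are a subsequence and a maximal accretive operator $A$ in $L^2(\Omega,m)$ with the following properties.
\begin{enumerate}
\item[(i)] $\|A^{-1}\|\le C$, and $G_nf\to A^{-1}f$ uniformly for every $f\in L^\infty(\Omega)$.
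\item[(ii)] $W\subset D(A)$, and $A=\LL$ on $W$.
\item[(iii)] Every $u\in D(A)$ satisfies (\ref{reg}) with $f=Au$.
\end{enumerate}
\end{lemma}

\begin{proof}
By (P1) and the separability of $L^d(\Omega)$, along a subsequence $G_nf$ converges uniformly to a limit $Gf$ for all $f\in L^\infty(\Omega)$. Lemma \ref{L:inverse} and (\ref{energy}) hold for $(a_n,m_n)$. Since $m_n\to m$ weakly, they give $\|Gf\|\le C\|f\|$ and $(Gf,f)\ge0$. So $G$ extends to a bounded accretive operator on $L^2(\Omega,m)$.

For $v\in W$, the function $G_n\LL v-v=G_n((a_n-a):D^2v)$ tends to zero by (P1). Thus $G\LL v=v$, and the range of $G$ is dense. If $Gf=0$, then $0\le(G(g+\tau f),g+\tau f)=(Gg,g)+\tau(Gg,f)$ for all $g$ and all $\tau\in\R$. Hence $f$ is orthogonal to the range, and $f=0$. Therefore $A=G^{-1}$ is maximal accretive, and (i) and (ii) hold.

For bounded $f$ and each ball $B$, the number $e_{G_nf}(B)$ computed with $m_n$ converges to $e_{Gf}(B)$. Indeed, it is the minimum of a quadratic function in finitely many variables, and the coefficients converge to those of a nondegenerate one. Fatou's lemma and Theorem \ref{T:reg} give (iii) for bounded $f$. The general case follows by density.
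\end{proof}

\begin{theorem}\label{T:kato}
For $0<t\le1+\delta$ we have $D(A^{t/2})=\HH^t=\{u:N_t(u)<\infty\}$, and
$$
\|A^{t/2}u\|\approx\|u\|_t\approx N_t(u).
$$
The constants may depend on $t$, but they are uniform for $\frac12\le t\le1+\delta$. In particular, $\|A^{1/2}u\|\approx N_1(u)$.
\end{theorem}

\begin{proof}
Put $K_j=K(h_j,u)$. We have $K(\rho,u)\le\|u\|\le CK_0$ and $K_j\le K_{j-1}\le4K_j$. By (\ref{Kfun}) and (\ref{mono}),
$$
\|A^{t/2}u\|^2\approx\sum_{j\ge0}4^{jt}K_j^2,\qquad
N_t(u)^2\approx\|u\|^2+\sum_{j\ge0}4^{jt}E_{h_j}(u)^2 .
$$
We prove three inequalities, allowing infinite values.

First take $z=Q_ju$ in the definition of $K_j$. Lemma \ref{L:spline} and Lemma \ref{L:operator}(ii) give
$$
K_j\le\sum_{i>j}\|u_i\|+C\sum_{i\le j}4^{i-j}\|u_i\| .
$$
As $0<t<2$, Young's convolution inequality yields $\|A^{t/2}u\|\le C\|u\|_t$.

Next, $\|u_{j+1}\|\le\|u-Q_ju\|\le CE_{\kappa h_j}(u)$. Together with (\ref{mono}), this gives $\|u\|_t\le CN_t(u)$.

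Finally, choose $z_i\in D(A)$ with $\|u-z_i\|+h_i^2\|Az_i\|\le2K_i$. Put $y_0=z_0$ and $y_i=z_i-z_{i-1}$. Then $\|y_i\|+h_i^2\|Ay_i\|\le CK_i$. Write $u=(u-z_j)+\sum_{i\le j}y_i$, and apply Lemma \ref{L:operator}(iii) to $y_i$ with $R=h_i$. We obtain
$$
E_{h_j}(u)\le C\sum_{i\le j}2^{-(j-i)(1+2\delta)}K_i .
$$
Since $t\le1+\delta$, Young's inequality gives $N_t(u)\le C\|A^{t/2}u\|$.
\end{proof}

\begin{theorem}\label{T:infsup}
Let $a$ be measurable and satisfy (\ref{ell}), let $m$ be any adjoint weight, and let $0<s\le\delta$. The form $b$ has a unique continuous extension from $V\times V$ to $\HH^{1+s}\times\HH^{1-s}$, and
\begin{equation}\label{infsup}
cs\,\|u\|_{1+s}\le\sup_{0\ne v\in\HH^{1-s}}\frac{b(u,v)}{\|v\|_{1-s}}\le\frac Cs\,\|u\|_{1+s}.
\end{equation}
For each $f\in\HH^{s-1}$ there is a unique $u\in\HH^{1+s}$ such that
\begin{equation}\label{var}
b(u,v)=(f,v)\qquad\forall v\in\HH^{1-s}.
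\end{equation}
If $f\in L^2(\Omega,m)$, then $u=A^{-1}f$ and $\|u\|_{1+\delta}\le C\|f\|$.
\end{theorem}

\begin{proof}
Let $\theta=(1-s)/2$. By Theorem \ref{T:kato}, $A^{1-\theta}$ is an isomorphism from $\HH^{1+s}$ onto $L^2(\Omega,m)$. By the same theorem and (P6), $A^{*\theta}$ is an isomorphism from $\HH^{1-s}$ onto $L^2(\Omega,m)$. Since $\tan\frac{\pi(1+2\theta)}4\le\frac4{\pi s}$,
$$
cs\|v\|_{1-s}\le\|A^{*\theta}v\|\le Cs^{-1}\|v\|_{1-s}.
$$
The form $(A^{1-\theta}u,A^{*\theta}v)$ therefore satisfies (\ref{infsup}), and it defines an isomorphism from $\HH^{1+s}$ onto $\HH^{s-1}$. For $u\in D(A)$ it equals $(Au,v)$, so it agrees with $b$ on $V\times V$. The extension is unique because $V$ is dense in both spaces. The last bound follows from Theorem \ref{T:kato} and (\ref{Kfun}), since $K(\rho,u)\le C\min(1,\rho^2)\|f\|$.
\end{proof}

Problem (\ref{var}) involves only $a$ and $m$. Hence $A$ does not depend on the smooth approximation or on the subsequence. This has a consequence for the {\em good solutions} of (\ref{model}), that is, the uniform limits of solutions for smooth matrices on $\R^d$ that satisfy (\ref{ell}) and converge to $a$ almost everywhere in $\Omega$.

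\begin{corollary}\label{C:good}
Let $f\in L^\infty(\Omega)$.
\begin{enumerate}
\item[(i)] For every smooth approximation of $(a,m)$, the whole sequence $G_nf$ converges uniformly to the solution of (\ref{var}).
\item[(ii)] Extend $a$ by $\alpha I$ to an open cube containing $\overline\Omega$, and then periodically. A function is a good solution if and only if it solves (\ref{var}) for some adjoint weight.
\item[(iii)] A strong solution $u\in C(\overline\Omega)\cap W^{2,d}_{\rm loc}(\Omega)$ of (\ref{model}) solves (\ref{var}) for every adjoint weight.
\end{enumerate}
\end{corollary}

\begin{proof}
Part (i) follows from Lemma \ref{L:operator}, applied to arbitrary subsequences. It gives the ``if'' in (ii). Conversely, let the matrices $a_n$ define a good solution. Replace them by $\chi_na_n+(1-\chi_n)\alpha I$, where the cutoffs $\chi_n$ equal $1$ on $\overline\Omega$ and have supports shrinking to $\overline\Omega$. Extend periodically, and apply Lemma \ref{L:weight} and (i).

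For (iii), let $\Omega'\Subset\Omega$. The Aleksandrov maximum principle \cite[Theorem 9.1]{gilbarg} gives
$$
\max_{\overline{\Omega'}}|u-G_nf|\le\max_{\partial\Omega'}|u-G_nf|+C\|(a_n-a):D^2u\|_{L^d(\Omega')} .
$$
Let $n\to\infty$, and then let $\Omega'$ exhaust $\Omega$.
\end{proof}

\section{Error Estimates}\label{S:err}
Let $0<s\le\delta$ and $f\in L^2(\Omega,m)$, and let $u$ solve (\ref{var}). The constants below are independent of $h$ and $s$.

\begin{lemma}\label{L:discrete}
For $F\in L^2(\Omega,m)$ and $v\in V_h$,
\begin{gather}
c\|F\|_{s-1}\le\3bar F\3bar\le C\big(\|F\|_{s-1}+h^{1-s}\|F\|\big),\label{res}\\
cs\|v\|_{1+s}\le\3bar\LL v\3bar\le Cs^{-1}\|v\|_{1+s}.\label{stab}
\end{gather}
\end{lemma}

\begin{proof}
The first term of $\3bar F\3bar^2$ is equivalent to $\sum_{j\le J}4^{-j(1-s)}\|F_j\|^2$. The remaining terms of $\|F\|_{s-1}^2$ add up to at most $h^{2-2s}\|F\|^2$. This proves (\ref{res}). By Lemma \ref{L:spline}, for $1\le t\le1+\delta$,
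\begin{equation}\label{inv}
\|\LL v\|\le C\sum_{j\le J}4^j\|v_j\|\le Ch^{t-2}\|v\|_t .
\end{equation}
Now (\ref{stab}) follows from (\ref{res}), from (\ref{infsup}), and from (\ref{inv}) with $t=1+s$.
\end{proof}

\begin{theorem}\label{T:error}
Algorithm \ref{A:pd} has a unique solution for every $h$, and
\begin{equation}\label{cea}
\|u-u_h\|_{1+s}\le\frac Cs\3bar f-\LL u_h\3bar\le\frac C{s^2}\inf_{v\in V_h}\big(\|u-v\|_{1+s}+h^{1-s}\|f-\LL v\|\big).
\end{equation}
With no further assumption on $a$, $f$ or $u$,
\begin{equation}\label{rough}
\|u-u_h\|_{1+s}\le Cs^{-2}h^{\delta-s}\|f\| .
\end{equation}
If $\Omega=(0,1)^d$ and $u\in W^{k+1,\infty}(\Omega)\cap W$, then
\begin{equation}\label{smooth}
\|u-u_h\|_{1+s}\le Cs^{-2}h^{k-s}m(\Omega)^{1/2}\|u\|_{W^{k+1,\infty}(\Omega)} .
\end{equation}
\end{theorem}

\begin{proof}
By (\ref{stab}), $S_h$ is positive definite, so the solution exists and is unique. For $v\in V_h$ we have $b(u-v,w)=(f-\LL v,w)$ for all $w\in\HH^{1-s}$. Thus (\ref{cea}) follows from (\ref{infsup}), (\ref{res}) and the minimality of $u_h$.

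Take $v=Q_Ju$. Then $\|u-v\|_{1+s}\le h^{\delta-s}\|u\|_{1+\delta}$. By (\ref{inv}), also $h^{1-s}\|\LL v\|\le Ch^{\delta-s}\|u\|_{1+\delta}$. Theorem \ref{T:infsup} now gives (\ref{rough}).

For (\ref{smooth}), normalize so that $m(\Omega)=1$ and $\|u\|_{W^{k+1,\infty}}=1$. The standard spline quasi-interpolants $I_ju\in V_j$ satisfy $\|D^l(u-I_ju)\|_{L^\infty}\le Ch_j^{k+1-l}$ for $l\le2$. Hence $\|u-Q_ju\|\le Ch_j^{k+1}$ for all $j$, and so $\|u-v\|_{1+s}\le Ch^{k-s}$. Moreover,
$$
\|f-\LL v\|\le\|\LL(u-I_Ju)\|+Ch^{-2}\|I_Ju-v\|\le Ch^{k-1}.
$$
Insert these bounds in (\ref{cea}).
\end{proof}

By (\ref{energy}) and (\ref{infsup}), $\|\nabla v\|\le Cs^{-1/2}\|v\|_{1+s}$ for $v\in W$. So (\ref{smooth}) gives the order $k-s$ for the weighted gradient error, however rough the coefficients are.

\begin{theorem}\label{T:cond}
The condition number of $\CC_{1+s}S_h$ is at most $Cs^{-4}$. Once the spline integrals have been assembled, the preconditioned conjugate gradient method reduces the error in $\HH^{1+s}$ by a factor $\eta\in(0,\frac12)$ in $O(\dim V_h\,|\log\eta|)$ operations, for fixed $s$.
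\end{theorem}

\begin{proof}
The first assertion follows from (\ref{bpx}) and (\ref{stab}). The matrices of $b$ and of $(\LL\cdot,\LL\cdot)$ are sparse. The operators $\CC_{1\pm s}$ are applied in $O(\dim V_h)$ operations by means of the B-spline refinement relation.
\end{proof}

\begin{remark}\rm
One need not know $\delta$. Running the algorithm with $s=0$ changes both terms of $\3bar\cdot\3bar$, and the preconditioner, only by bounded factors from their values at $s=1/J$. So, for $J\ge1/\delta$, the proofs above bound the error in $\HH^1$ by $O(h^\delta|\log h|^2)$ in (\ref{rough}) and by $O(h^k|\log h|^2)$ in (\ref{smooth}). The condition number is $O(|\log h|^4)$.
\end{remark}

\section{A Counterexample}\label{S:counter}
In view of (\ref{energy}), one might expect $b$ to be coercive in the norm $\|\nabla v\|+\|v\|$, and $N_1(v)$ to be equivalent to $\|\nabla v\|$. Both expectations are wrong.

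We use the following fact from convex integration \cite[Lemma 3.2]{ms}. A {\em laminate of finite order} is a probability measure on matrices obtained from a Dirac mass at $P_0$ by finitely many splittings. Each splitting replaces an atom by two matrices that have this atom as their weighted mean and differ by a matrix of rank one. Given such a laminate, a bounded open set $U$ and a small $\eta>0$, there is a Lipschitz map equal to $P_0x$ on $\partial U$ whose gradient is within $\eta$ of an atom almost everywhere. The volume fractions are the weights of the atoms.

\begin{theorem}\label{T:counter}
Let $d=2$. There are a measurable matrix $a$ with eigenvalues in $[\frac1{21},\frac{20}{21}]$, an adjoint weight $m$, and nonzero functions $v_n\in C_c^\infty(\Omega)$ such that $\|\nabla v_n\|/\|v_n\|\to0$. Consequently $b(v_n,v_n)/\|v_n\|^2\to0$, and there is no constant $C$ with $\|A^{1/2}v\|\le C\|\nabla v\|$ for all $v\in C_c^\infty(\Omega)$.
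\end{theorem}

\begin{proof}
For a Lipschitz map $(w,\zeta):\R^2\to\R^2\times\R$, put $\sigma=\cof(\sym\nabla w)$ and $\xi=\nabla\zeta$. Then $\sum_{i,j}\partial^2_{ij}\sigma_{ij}=0$ in the sense of distributions. Suppose that two states $(\sigma_1,\xi_1)$ and $(\sigma_2,\xi_2)$ satisfy, for a unit vector $\nu$,
\begin{equation}\label{rank}
(\sigma_1-\sigma_2)\nu\cdot\nu=0,\qquad\xi_1-\xi_2\parallel\nu .
\end{equation}
Then $\cof(\sigma_1-\sigma_2)=\sym(g\otimes\nu)$ for some $g\in\R^2$. Hence every splitting of states that satisfies (\ref{rank}) lifts to a rank-one splitting of the $3\times2$ matrix $\nabla(w,\zeta)$.

Split the state $(I,e_1)$, with equal weights and $\nu=e_2$, into
$$
\sigma^\pm=\begin{pmatrix}1&\pm4/5\\ \pm4/5&1\end{pmatrix},\qquad\xi^\pm=(1,\mp4/5).
$$
For $\nu=\xi^\pm/|\xi^\pm|$ we have $\sigma^\pm\nu\cdot\nu=9/41$. We may therefore split again:
$$
(\sigma^\pm,\xi^\pm)=\tfrac12\big(\tfrac9{41}I,\,2\xi^\pm\big)+\tfrac12\big(2\sigma^\pm-\tfrac9{41}I,\,0\big).
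$$
The last matrix has eigenvalues $693/205$ and $37/205$, whose ratio is less than $19$. The mean of $\sigma\xi\cdot\xi$ has dropped from $1$ to
$$
\tfrac12\cdot\tfrac9{41}\cdot4\cdot\tfrac{41}{25}=\tfrac{18}{25}.
$$

The atoms with $\xi\ne0$ again have an isotropic $\sigma$. After rotation and scaling, we can repeat the two splittings on them. Starting from any state $(I,\xi_0)$, after $l$ rounds the mean of $\sigma\xi\cdot\xi$ is $(18/25)^l|\xi_0|^2$. Every atom has a positive definite $\sigma$ with eigenvalue ratio less than $19$. So on any triangle $T$ there is a Lipschitz map $(w,\zeta)$ with the following properties: $w=x$ on $\partial T$; $\zeta$ equals a prescribed affine function on $\partial T$; $\sigma$ is positive definite with eigenvalue ratio at most $20$; and $\int_T\sigma\nabla\zeta\cdot\nabla\zeta\,dx$ is as small as we wish.

Choose disjoint discs $D_n\subset\Omega$. In each, take a continuous, compactly supported, piecewise affine function $\varphi_n$ that equals $1$ on an open set $O_n\ne\emptyset$. Apply the construction on every triangle on which $\nabla\varphi_n\ne0$, and put $\sigma=I$ everywhere else. This turns $\varphi_n$ into a Lipschitz function $\zeta_n$ with compact support in $D_n$, such that $\zeta_n=1$ on $O_n$ and
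$$
\int\sigma\nabla\zeta_n\cdot\nabla\zeta_n\,dx\le|O_n|/n .
$$

Set $m=\operatorname{tr}\sigma$ and $a=\sigma/m$. Since $\int_{D_n}m\,dx=2|D_n|$, the perturbations of $I$ in the discs are summable in $L^1$. Therefore (\ref{adj}) holds. We have $\|\nabla\zeta_n\|^2\le21|O_n|/n$ and $\|\zeta_n\|^2\ge2|O_n|$. As $m$ is bounded on each $D_n$, mollifying $\zeta_n$ gives $v_n$. The last assertions follow from (\ref{energy}) and from the bound $\|v\|\le C\|A^{1/2}v\|$ in Theorem \ref{T:kato}.
\end{proof}

\end{document}
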